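\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thr}{Theorem}
\newtheorem{lem}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{prob}[thr]{Problem}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\F{\mathcal{F}}
\def\Sc{\mathcal{S}}
\def\V{\mathcal{V}}
\def\Oc{\mathcal{O}}
\def\eps{\varepsilon}
\def\rp{\operatorname{rk}_+}
\def\xc{\operatorname{xc}}

\begin{document}

\title[A universality theorem for polygons]{A universality theorem for \\ extended formulations of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The extension complexity of a convex polygon is the nonnegative rank of its slack matrix, which is a matrix of rank three. We prove that the optimal nonnegative factorizations of these matrices are universal. Namely, the zero set of any rational polynomial in a unit cube is isomorphic to the space of factorizations of a prescribed size of the slack matrix of some rational polygon, and this polygon can be found in randomized polynomial time. It follows that the extension complexity of polygons and the nonnegative rank of rank-three matrices are $\exists\mathbb{R}$-complete under randomized reductions. It also follows that there are rational polygons none of whose smallest extended formulations is rational.
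\end{abstract}

\maketitle

\section{Introduction}

A \textit{factorization of size $k$} of a nonnegative matrix $M$ is a family of $k$ nonnegative rank-one matrices whose sum is $M$, and the least possible size is the \textit{nonnegative rank} $\rp(M)$. The \textit{extension complexity} $\xc(P)$ of a polytope $P$ is the least number of facets of a polytope that projects onto $P$. By a theorem of Yannakakis~\cite{Yan}, it equals the nonnegative rank of the slack matrix of $P$, whose conventional rank is $\dim P+1$.

\smallskip

The nonnegative rank is NP-hard to compute~\cite{Vav}, although the condition $\rp(M)\leqslant k$ can be tested in polynomial time if $k$ is fixed~\cite{AGKM}. Shitov~\cite{Shi} proved that spaces of factorizations are universal and deduced that the general problem is $\exists\R$-complete, that is, equivalent to the existential theory of the reals. A universality theorem for nested polytopes was obtained in~\cite{DHM}. These hardness results need the rank, or the dimension, to grow with the input. The following question goes back to Gillis and Glineur~\cite{GG} and is recorded as open in~\cite{Shi}.

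\begin{prob}\label{prmain}
How hard is it to compute the nonnegative rank of a matrix whose conventional rank is bounded?
\end{prob}

The two ranks are equal for matrices of rank at most two~\cite{CR}, so the first case of interest is rank three, which includes the slack matrices of polygons. One could expect this case to be easy. The \textit{restricted} nonnegative rank of~\cite{GG} is computable in polynomial time in rank three and becomes NP-hard only in rank four. Also, the rational matrix of Chistikov, Kiefer, Maru\v{s}i\'c, Shirmohammadi and Worrell~\cite{CKMSW} that has no rational optimal factorization is of rank four. We show that polygons are in fact as hard as arbitrary matrices.

\begin{thr}\label{thrhard}
Given a convex polygon $P$ with rational vertices and an integer $k$, it is $\exists\R$-complete under randomized polynomial-time reductions to decide if $\xc(P)\leqslant k$. The same is true of the condition $\rp(M)\leqslant k$ for rational matrices of rank three.
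\end{thr}

The reduction never errs on positive instances, so neither problem has a polynomial-time algorithm unless $\mathrm{NP}=\mathrm{ZPP}$. We do not know whether the randomness can be avoided. We deduce Theorem~\ref{thrhard} from a universality theorem for polygons. This theorem also gives a negative answer, already in the plane, to the question of whether a rational polytope always has a rational extension of the smallest size; see~\cite{AADH, OVW}.

\smallskip

Our proof takes from~\cite{Shi} the plan of building a rigid object with a few unknown entries and imposing equations on them. The gadgets of~\cite{Shi} increase the rank, so we need a different source of rigidity. The recent passage from matrices to polytopes in~\cite{Liu} likewise increases the dimension. (That paper credits a related argument to a 2026 collection of manuscripts by Shitov, which we have not seen.) We start instead from the lower bounds for generic polygons, which were obtained from transcendence degrees by Fiorini, Rothvo{\ss} and Tiwary~\cite{FRT} and from a sharper count of parameters by Padrol~\cite{Pad}. We construct polygons for which Padrol's count is almost tight, and our main step is to show that this determines their optimal factorizations up to a few entries. The polygons are shadows of deformed cubes, and they use the folding familiar from Goldfarb's cubes (see~\cite{AZ}) and from the work of Ben-Tal and Nemirovski~\cite{BN}. Infinitesimal rigidity of factorizations was studied in~\cite{KK} in the case when the two ranks are equal, and the use of incompressible random data in a reduction resembles Hirahara's work on circuit minimization~\cite{Hir}.

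\section{The Universality theorem and its consequences}

We identify vectors in $\R^2$ with linear forms on $\R^2$. Let $P$ be a convex polygon and $\varphi_P(\omega)=\max_{p\in P}p(\omega)$ its support function. The \textit{slack matrix} of $P$ has a row for every vertex $p$, a column for an outer normal $\omega$ of every edge, and the entries $\varphi_P(\omega)-p(\omega)$. If $P$ is rational, then we choose rational normals.

\medskip

\textbf{The Universality Theorem for Polygons.}

Let $F$ be the set of zeros in $[0,1]^n$ of a polynomial $f\in\Q[\xi_1,\ldots,\xi_n]$. There are a rational convex polygon $P$, an integer $k\leqslant\xc(P)$, and matrices $A_1(\xi),\ldots,A_k(\xi)$ over $\Q[\xi_1,\ldots,\xi_n]$ such that

\noindent (1) the map $\xi\mapsto\{A_1(\xi),\ldots,A_k(\xi)\}$ is a bijection from $F$ to the set of unordered factorizations of size $k$ of the slack matrix of $P$;

\noindent (2) every $\xi_i$ is an affine function over $\Q$ of a single entry of one of these matrices.

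A randomized algorithm with polynomial expected running time\footnote{The input is a list of monomials with binary coefficients and unary exponents. We make no attempt to reduce the degree of the running time, which is very large.} outputs a pair $(P,k)$ that has these properties with probability at least $0.99$. If $F$ is non-empty, then every possible output satisfies $\xc(P)\leqslant k$.

\medskip

\begin{proof}[Proof of Theorem~\ref{thrhard}]
Both problems are in $\exists\R$. It is $\exists\R$-hard to decide if a system of equations of the forms $x=1$, $x+y=z$, $xy=1$ has a solution in $[1/2,2]^n$, see~\cite{AAM}. We rescale this cube to $[0,1]^n$, take the sum of squares of the equations, and apply the Universality theorem. If the algorithm runs for too long, we output a fixed positive instance.
\end{proof}

Cohen and Rothblum~\cite{CR} asked how the nonnegative rank depends on the field in which the factorization is sought. It does not depend on the field in rank at most two. In rank three, any prescribed real algebraic number can be necessary.

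\begin{cor}\label{corfield}
For every real algebraic number $\alpha$ there is a rational polygon $P$ with the following property. The slack matrix of $P$ has a factorization of size $\xc(P)$ over a subfield $\F\subset\R$ if and only if $\alpha\in\F$.
\end{cor}

\begin{proof}
After a rational affine change of the variable, $\alpha$ is the only root of its minimal polynomial in $[0,1]$. For this polynomial, the theorem gives a polygon with a unique optimal factorization, and its entries generate $\Q(\alpha)$.
\end{proof}

Yannakakis's theorem holds over every ordered field, so the choice $\alpha=\sqrt2$ gives a rational polygon with no rational extension of the smallest size.

\begin{cor}
Every non-empty finite simplicial complex is homeomorphic to the space of unordered optimal factorizations of the slack matrix of a rational polygon.
\end{cor}

\begin{proof}
Take $f=(\xi_1+\ldots+\xi_n-1)^2+\sum_N\prod_{i\in N}\xi_i$, where $N$ runs over the non-faces. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.
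\end{proof}

Sections~\ref{secnet}--\ref{secrig} contain the proof of the Universality theorem. Section~\ref{secnet} describes extended formulations of a special form, which we call networks. In Section~\ref{secenc} we express the equation $f=0$ by tests on a network with unknown weights, and in Section~\ref{secpoly} we record these tests on the boundary of a polygon. Sections~\ref{secdiv} and~\ref{secrig} show that every factorization of the relevant size comes from our network.

\section{The proof: A `network gadget'}\label{secnet}

A \textit{network} with \textit{gates} $1,\ldots,m$ consists of a real $m\times m$ matrix $W$ with zero diagonal and linear forms $\ell_1,\ldots,\ell_m$ on $\R^2$. For $z,y\in\R^m$ and $\omega\in\R^2$ we write
$$\bar z_j=1-z_j+\sum_iW_{ij}z_i,\qquad \bar y_i=y_i-\ell_i(\omega)-\sum_jW_{ij}y_j,\qquad \pi(z)=\sum_iz_i\ell_i.$$
Expanding the products, we get
\begin{equation}\label{eqdual}
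\sum_iy_i-\pi(z)(\omega)=\sum_iz_i\bar y_i+\sum_i\bar z_iy_i.
\end{equation}
We call $z$ \textit{feasible} if $z,\bar z\geqslant0$, and we call $y$ \textit{feasible at $\omega$} if $y,\bar y\geqslant0$. The network \textit{realizes} a polygon $P$ if every vertex of $P$ equals $\pi(z)$ for a feasible $z$, and every edge normal $\omega$ admits a feasible $y$ with $\sum y_i=\varphi_P(\omega)$. Any choice of these vectors turns~\eqref{eqdual} into a decomposition of the slack matrix into $2m$ nonnegative terms of rank at most one, and we say that it \textit{comes from} the network. In this case~\eqref{eqdual} also shows that $\pi$ maps the feasible vectors onto $P$, so
\begin{equation}\label{eqweak}
\pi(z)(\omega)\leqslant\varphi_P(\omega)\leqslant\sum_iy_i\quad\mbox{for all $\omega$ and all feasible $z$ and $y$.}
\end{equation}

Let $S$ be a set of gates. We define numbers $z_i(S)$ and linear forms $y_i(S)$ by the equations $\bar z_i=\bar y_i=0$ for $i\in S$ and $z_i=y_i=0$ for $i\notin S$. If $W_S$ is the principal submatrix on $S$, then the parts of these vectors indexed by $S$ are
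\begin{equation}\label{eqinv}
z(S)^\top=(1,\ldots,1)(\mathrm{Id}-W_S)^{-1},\qquad y(S)=(\mathrm{Id}-W_S)^{-1}(\ell_i)_{i\in S},
\end{equation}
whenever the inverse exists. We set $p(S)=\pi(z(S))=\sum_iy_i(S)$.

A network is \textit{tame} if $\sum_i|W_{ij}|<1/4$ for every $j$. In this case the equations
$$y_i=(a_i)_+=\max\{a_i,0\},\qquad a_i=\ell_i(\omega)+\sum_jW_{ij}y_j$$
have a unique solution for every $\omega$, since they define a contraction in the $1$-norm. We call $a_i$ and $y_i$ the \textit{input} and the \textit{output} of gate $i$. A gate is \textit{on} if its input is positive, and the set of such gates is the \textit{pattern} at $\omega$. (These are ReLU networks, possibly with cycles; see~\cite{HL} for their relation to extended formulations.)

\begin{lem}\label{lemtame}
Let $S$ be the pattern of a tame network at $\omega$. Then $z(S)$ is feasible, its entries are at most $4/3$, and we have $z_j(S)>0$ for $j\in S$ and $\bar z_j(S)>0$ for $j\notin S$. The sum of the outputs equals $p(S)(\omega)$, and this is the maximum of $\pi(z)(\omega)$ over feasible $z$. No other feasible $y$ has this sum. If no input vanishes at $\omega$, then $z(S)$ is the only maximizer.
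\end{lem}

\begin{proof}
The equations $z_j=1+\sum_{i\in S}W_{ij}z_i$ for $j\in S$ give $\max|z_j|\leqslant4/3$. Hence $1+\sum_iW_{ij}z_i\geqslant2/3$ for all $j$, which proves the first assertion. The output vector is feasible, and the right-hand side of~\eqref{eqdual} vanishes for this vector and $z(S)$. So both vectors are optimal. Every term on that side has to vanish for any optimal pair, which gives the assertions on uniqueness.
\end{proof}

\section{The proof: Encoding a polynomial equation}\label{secenc}

We introduce a variable for every partial product in every monomial of $f$. The equation $f=0$ becomes a linear equation together with equations $\xi_l=\xi_i\xi_j$. We replace each of the latter by
$$\xi_{i'}=\xi_i,\qquad\xi_{j'}=\xi_j,\qquad\xi_l=\xi_{i'}\xi_{j'}$$
with two fresh variables, and we call $(i',j')$ a \textit{link}. Finally, every variable $\xi_i$ receives a \textit{twin} $\xi_{i^*}$ and the equation $\xi_i+\xi_{i^*}=1$; we put $i^{**}=i$. By a \textit{solution} we mean a solution of this system with all values in $[0,1]$. The new variables are polynomials in the old ones, so we can identify the solutions with the points of $F$. Using twins and scaling, we write every linear equation in the form $\sum\lambda_i\xi_i=\lambda_0$, where the coefficients that occur on the left belong to $(0,1]$. None of these equations contains both ends of a link.

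Let $0<\eps<1/16$ be rational. The \textit{small network} has two \textit{variable gates} $u_i,v_i$ for every variable $\xi_i$, and we call $\{u_i,v_i\}$ a \textit{free pair}. Its weights are
$$W_{v_iu_i}=x_i,\qquad W_{u_iv_i}=w_i,\qquad W_{u_{j'}v_{i'}}=\eps\mbox{ for every link $(i',j')$},$$
and zero elsewhere. The \textit{free entries} $x_i,w_i$ are unknown real numbers. In this section, a vector $I$ indexed by the gates takes the place of $(\ell_i(\omega))$.

A \textit{test} consists of such a vector $I$, a set $G$ of gates, and a number $b$. We describe $I$ by the values $I[i]=(I_{u_i},I_{v_i})$, which are $(-1,-1)$ unless specified. For every $i$ we have the tests

\smallskip

\noindent (T1) $I[i]=(0,1)$, $G=\{v_i\}$, $b=1$;

\noindent (T2) $I[i]=(1,-2\eps)$, $G=\{u_i\}$, $b=1$;

\noindent (T3) $I[i]=I[i^*]=(1,0)$, $b=2+3\eps$;

\noindent (T4) $I[i]=I[i^*]=(1,1)$, $b=4+3\eps$.

\smallskip

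\noindent For every equation $\sum\lambda_i\xi_i=\lambda_0$ and every equation $\xi_l=\xi_{i'}\xi_{j'}$ we have, respectively,

\smallskip

\noindent (T5) $I[i]=(\lambda_i,0)$ for the variables that occur, $b=(1+\eps)\sum\lambda_i+\eps\lambda_0$;

\noindent (T6) $I[i']=(1,0)$, $I[j']=(0,0)$, $I[i'^*]=(1+\eps+\eps^2,0)$, $I[j'^*]=I[l^*]=(\eps^2,0)$.

\smallskip

\noindent In (T3)--(T6), the set $G$ is the union of the free pairs on which $I$ was specified. To define $b$ in (T6), suppose that $w=0$ and $x_i=\eps(1+\xi_i)$, where the $\xi_i\in[0,1]$ satisfy the twin equations. The gates $u_{i'},v_{i'},u_{j'},v_{j'}$ have the outputs $1$, $x_{i'}$, $\eps x_{i'}$, $\eps x_{i'}x_{j'}$. A twin with $I[i^*]=(\lambda,0)$ contributes $\lambda(1+2\eps-\eps\xi_i)$. So the sum of the outputs is a constant plus $\eps^3(\xi_{i'}\xi_{j'}-\xi_l)$, and we take this constant as $b$. Similarly, the sum of the outputs in (T5) is $b+\eps(\sum\lambda_i\xi_i-\lambda_0)$.

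We call $(x,w)$ \textit{correct} if $w=0$ and $x_i=\eps(1+\xi_i)$ for a solution $\xi$.

\begin{lem}\label{lemtests}
(1) If $(x,w)$ is correct, then in every test the outputs sum to $b$, the inputs in $G$ are positive, and the other inputs are nonpositive.

\noindent (2) Suppose that, in every test, $z\cdot I\leqslant b$ for all feasible $z$ with entries at most $2$, and $\sum y_i\geqslant b$ for all feasible $y$ with entries at most $3$. Then $(x,w)$ is correct.
\end{lem}

\begin{proof}
The outputs in (1) are at most $3$, so a link cannot turn on a gate at which $I$ equals $-1$. The rest of (1) is a direct evaluation, done above for (T5) and (T6).

To prove (2), we consider the convex sets
$$Z_i=\{(\alpha,\beta)\geqslant0:\ \alpha\leqslant1+x_i\beta,\ \beta\leqslant1+w_i\alpha\}.$$
The links have positive weights, so every point of $\prod Z_i$ is feasible. By (T1) and (T2), the points of $Z_i\cap[0,2]^2$ satisfy $\beta\leqslant1$ and $\alpha\leqslant1+2\eps$. Since $Z_i$ is convex and contains zero, these bounds hold on all of $Z_i$.

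Let $(\alpha_i,\beta_i)$ maximize $\alpha+\beta$ on $Z_i$. By linear programming duality, the pair $\{u_i,v_i\}$, taken alone, has a vector $y$ that is feasible at $(1,1)$ and has the sum $\alpha_i+\beta_i\leqslant3$. These vectors for $i$ and $i^*$, extended by zeros, form a feasible vector for (T4), because $-1+3\eps<0$. Thus $\alpha_i+\alpha_{i^*}+\beta_i+\beta_{i^*}\geqslant4+3\eps$, while (T3) gives $\alpha_i+\alpha_{i^*}\leqslant2+3\eps$. It follows that $\beta_i=1$ and $\alpha_i+\alpha_{i^*}=2+3\eps$, and so $\alpha_i\geqslant1+\eps$. The inequalities of $Z_i$ now give $x_i\geqslant\eps$ and $w_i\geqslant0$. Therefore $Z_i$ contains the point $(1+x_i,\,1+w_i(1+x_i))$, which forces $w_i=0$, $x_i\leqslant2\eps$ and $\alpha_i=1+x_i$.

We have shown that $x_i=\eps(1+\xi_i)$, where the $\xi_i\in[0,1]$ satisfy the twin equations. In particular, the small network is tame, and Lemma~\ref{lemtame} shows that the outputs sum to $b$ in every test. The tests (T5) and (T6) give the remaining equations.
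\end{proof}

We arrange the tests into a sequence $(I^1,b^1),\ldots,(I^T,b^T)$. Let $-\mathbf1$ be the vector all of whose entries are $-1$. The sequence begins with $(-\mathbf1,0)$, and every test appends the four terms $(I^\circ,0)$, $(I,b)$, $(I^\circ,0)$, $(-\mathbf1,0)$, where $I^\circ$ equals $0$ on $G$ and $-1$ elsewhere. Let $I(s)$ and $b(s)$ interpolate this sequence linearly between the integers $s=1,\ldots,T$. For $s\geqslant T$ we put $I(s)=-\mathbf1$. For $s\leqslant1$ we put $I_g(s)=n_g(s-1)-1$, where the $n_g$ number the variable gates consecutively starting from $2$. In both ranges $b(s)=0$.

\begin{lem}\label{lempath}
If $(x,w)$ is correct, then the outputs at $I(s)$ sum to $b(s)$. Between consecutive integers, the pattern is constant, it does not depend on the solution, and no input vanishes.
\end{lem}

\begin{proof}
All inputs are negative except on the segments joining $I^\circ$ and $I$. Let $a,y$ be the inputs and outputs at $I$. At $(1-\lambda)I^\circ+\lambda I$ the outputs are $\lambda y$, and the inputs are $\lambda a_g$ on $G$ and $\lambda a_g-(1-\lambda)$ elsewhere. It remains to use Lemma~\ref{lemtests}(1).
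\end{proof}

\section{The proof: Constructing the polygon}\label{secpoly}

We enlarge the small network. The \textit{program gates} are the variable gates and $T$ new \textit{clock gates}, which will run through the tests. Let $q$ be the number of program gates, and let
$$\delta=q^2+q+2.$$
The total number of gates is the least $m\geqslant C\delta^2$ for which $K=m-q$ is even, where $C$ is a sufficiently large absolute constant. The remaining $K$ gates are \textit{auxiliary}. They consist of $D$ \textit{control gates} $1,\ldots,D$ and $K-D$ \textit{data gates}, where $D=O(\log m)$ is odd and is chosen in the next lemma. A set of at most ten non-control gates is \textit{admissible} if it contains no free pair.

\begin{lem}\label{lemsets}
In polynomial expected time, one can assign a subset $C_i$ of $\Gamma=\{2,4,\ldots,D-1\}$ to every non-control gate $i$ so that the following holds. The two sets of any free pair are disjoint, and for every admissible $A$ the set $C_A=\Gamma\cap\bigcap_{i\in A}C_i$ satisfies $|C_A|\geqslant1000$ and $|C_A\cap C_i|\leqslant|C_A|/3$ for all non-control $i\notin A$.
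\end{lem}

\begin{proof}
Put each element of $\Gamma$ into each $C_i$ with probability $1/4$. The choices are independent, except that they exclude each other within a free pair. If $|\Gamma|$ is a large multiple of $\log m$, then the Chernoff bound shows that, with probability at least $1/2$, all the $O(m^{11})$ cardinalities in question are within ten percent of their means. We check the required properties and repeat if necessary.
\end{proof}

Inputs and outputs are positively homogeneous in $\omega=(\sigma,\tau)$, so we work on the closed curve $|\sigma|+|\tau|=1$. We set
$$c_1=\sigma,\qquad c_2=\tau,\qquad c_{j+1}=|c_1|+|c_2|-2|c_j|\quad(2\leqslant j<D),\qquad\eta_j=(c_j)_+.$$
Since $|c_j|=2\eta_j-c_j$, every $c_j$ is an integer combination of $\sigma,\tau,\eta_1,\ldots,\eta_{j-1}$. So we can give the control gate $j$ the input $\nu^jc_j$ and the output $\nu^j\eta_j$, where $\nu>0$ is small. The map $c\mapsto1-2|c|$ sends each half of $[-1,1]$ onto $[-1,1]$. Hence the zeros of the $c_j$ are distinct and cut the curve into $2^D$ arcs, one for each pattern of the control gates. The closed arc $J$ on which all the $\eta_j$ vanish is the segment from $(0,-1)$ to $(-2^{2-D},2^{2-D}-1)$. On the two adjacent arcs, the control patterns are $\{1\}$ and $\{D\}$. Let $o$ and $s$ be the linear forms such that $o=1$ on $J$, and $s$ runs from $0$ to $T+1$ along $J$.

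A non-control gate $i$ receives the input
\begin{equation}\label{eqinput}
a_i=\nu^{D+1}\Big(\sum_{j\in C_i}\eta_j-\kappa_i\sum_{j=1}^D\eta_j\Big)+d_i,\qquad 0.8\leqslant\kappa_i\leqslant0.9.
\end{equation}
Here $d_i=-\eps o$ for a data gate, and $d_i=\eps(s-to)$ for the $t$th clock gate, whose output we denote by $y_{[t]}$. For a variable gate $g$ we put
$$d_g=\eps^2\big(n_g(s-o)-o\big)+\eps\sum_{t=1}^T\lambda_{gt}\,y_{[t]}+\sum_{g'}W_{gg'}y_{g'},$$
where $\lambda_{gt}$ is the jump of the slope of $I_g(s)$ at $s=t$, and the last sum is that of the small network. On $J$ we have $y_{[t]}=\eps(s-t)_+$, so the small network is fed with $\eps^2I(s)$. The forms $\ell_i$ of the program gates vanish on $J$ at the distinct points $s=t$ and $s=1+1/n_g$, and so they are pairwise non-proportional.

We take $\nu$ and then $\eps$ so small that the network is tame whenever $w=0$ and $0\leqslant x_i\leqslant2\eps$. The \textit{reference network} is the one with $x=w=0$. The \textit{window} is the part of $J$ where $1/2<s<T+1/2$, and $\Delta$ is its complement in the curve.

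\begin{lem}\label{lemref}
If $\eps$ is small enough, then the $\kappa_i$ can be chosen so that the reference network has the following properties.

\noindent (1) We have $a_{u_i}+a_{v_i}+2\eps y_{u_i}<0$ on $\Delta$ for all $i$.

\noindent (2) Let $A$ be admissible, and let $C'$ be a set of control gates that differs from $C_A$ in at most eight elements. Then $A\cup C'$ is the pattern on some open arc of $\Delta$.

\noindent (3) There are polynomially many points of $\Delta$ at which an input vanishes. At each of these \emph{breakpoints}, exactly one input vanishes, and it changes its sign.
\end{lem}

\begin{proof}
The functions $d_i$ and their slopes are $O(\eps)$, uniformly in the $\kappa_i$. The inputs of the variable gates are negative on $\Delta\cap J$. They decrease as we leave $J$ along an adjacent arc, because there the first term of~\eqref{eqinput} is $-\nu^{D+1}\kappa_i\eta_1$ or $-\nu^{D+1}\kappa_i\eta_D$. On the rest of $\Delta$, the sum $\sum\eta_j$ is bounded away from zero, and $a_{u_i}+a_{v_i}\leqslant-0.6\,\nu^{D+1}\sum\eta_j+O(\eps)$ since $C_{u_i}\cap C_{v_i}=\varnothing$. This proves (1).

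Consider the arc with the control pattern $C'$. For all but at most eight $j\in C_A$ we have $c_j>0>c_{j+1}$, which implies $\eta_j>1/2$. So $\sum\eta_j\geqslant(|C_A|-8)/2\geqslant496$, and all the $\eta_j$ are at most $1$. If $i\in A$, then the terms outside $C_i$ contribute at most $8$ to this sum. If $i\notin A$, then the terms in $C_i$ contribute at most $|C_A|/3+8<0.7\sum\eta_j$. Now (2) follows from~\eqref{eqinput}.

The non-control gates can be arranged into five layers, each of which depends only on the control gates and the preceding layers. We choose the $\kappa_i$ one at a time in this order. The input $a_i$ has no zeros on $\Delta\cap J$. Outside $J$ we have $\sum\eta_j>0$, so every zero of an earlier input is a zero of $a_i$ for only one value of $\kappa_i$, and we avoid these values. The input $a_i$ is linear between consecutive zeros of the inputs in the control gates and the preceding layers. So it has at most one zero on each such arc, and it changes its sign there. The number of breakpoints is at most $2^D(m+1)^5$.
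\end{proof}

Now we perturb the network. We add a separate parameter to every off-diagonal $W_{ij}$ such that $i$ or $j$ is auxiliary, and to both coordinates of $\ell_i$ for every auxiliary $i$. The vector $\theta$ of these parameters has
\begin{equation}\label{eqcount}
m(m-1)-q(q-1)+2(m-q)=m^2+m+2-\delta
\end{equation}
coordinates, and we let them range in a small interval $(-\zeta,\zeta)$. From now on, the term `reference network' includes this perturbation.

If $\zeta$ is small, then tameness and Lemma~\ref{lemref} remain valid, with the same sequence of patterns along $\Delta$. Indeed, a breakpoint between $S$ and $S\cup\{i\}$ moves to the nearby zero of the nonzero form $a_i(S)=\ell_i+\sum_jW_{ij}y_j(S)$. The vectors $y(S)$ and $y(S\cup\{i\})$ agree at this point, the other inputs keep their signs at it, and the signs between the breakpoints follow by linearity. By~\eqref{eqdual}, we have
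\begin{equation}\label{eqjump}
p(S\cup\{i\})-p(S)=z_i(S\cup\{i\})\,a_i(S)\neq0.
\end{equation}
We also require the following property, which clearly holds for $\theta=0$:

\smallskip

\noindent $(*)$ in the closure of the window, the expressions $\ell_i(\omega)+\sum_jW_{ij}y_j$ for auxiliary $i$ are negative whenever $y$ is zero on the auxiliary gates and lies in $[0,1]$ on the others.

\smallskip

The constants in the estimates above are at most exponential in a polynomial of the input size. The conditions on $\theta$ amount to polynomially many strict inequalities, which hold at $\theta=0$ and involve only the weights and ratios of determinants as in~\eqref{eqinv}. So $\nu,\eps,\kappa_i,\zeta$ can be taken to be rational numbers computable in polynomial time. We also assume $\eps(T+1)\leqslant1$.

Let $\varphi$ be the positively homogeneous function that equals the sum of the outputs of the reference network on $\Delta$, and equals
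\begin{equation}\label{eqwindow}
\eps\sum_{t=1}^T(s-t)_++\eps^2b(s)
\end{equation}
in the window. By $(*)$, the two formulas agree where $1/2\leqslant s\leqslant1$ or $T\leqslant s\leqslant T+1/2$. The first of them is convex by Lemma~\ref{lemtame}, and the slope of the second jumps by $\eps+O(\eps^2)>0$ at $s=1,\ldots,T$. So $\varphi$ is locally convex away from the origin, and hence convex. It is the support function of a polygon $P_\theta$. By~\eqref{eqjump}, the edge normals of $P_\theta$ are the breakpoints in $\Delta$ and the points $s=1,\ldots,T$ of the window. We scale them to be rational functions of $\theta$. For rational $\theta$, the polygon is computable in polynomial time, and no solution of $f=0$ is needed for this.

\begin{thr}\label{thrnet}
Let the free entries have arbitrary real values $(x,w)$. The network realizes $P_\theta$ if and only if $(x,w)$ is correct. If it is correct and corresponds to $\xi\in F$, then exactly one factorization $A(\xi,\theta)$ comes from the network. Its entries are polynomials in $\xi$ over $\Q(\theta)$, and every $\xi_i$ is an affine function over $\Q(\theta)$ of one entry. Different points of $F$ give different unordered factorizations.
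\end{thr}

\begin{proof}
Suppose that the network realizes $P_\theta$, and let $\omega$ be the point $s=t$ of the window. Take a vector with entries at most $3$ that is feasible for the small network at $I^t$. We multiply it by $\eps^2$ and extend it by $\eps(t-t')_+$ at the $t'$th clock gate and by zeros at the auxiliary gates. The result is feasible at $\omega$ by $(*)$. So~\eqref{eqweak} and~\eqref{eqwindow} show that the sum of the original vector is at least $b^t$.

Next, take a feasible vector $z$ of the small network with entries at most $2$. We extend it by $z_j=1+\sum_gW_{gj}z_g$ at each of the first $t$ clock gates, where $g$ runs over the variable gates, and by zeros elsewhere. The columns of $W$ at the new gates contain no free entries and have absolute sums below $1/4$, so the extension is feasible. For this extension, $\pi(z)(\omega)=\eps\sum_{t'}(t-t')_++\eps^2\sum_gz_gI^t_g$. Hence $\sum_gz_gI_g^t\leqslant b^t$ by~\eqref{eqweak}, and $(x,w)$ is correct by Lemma~\ref{lemtests}(2).

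Conversely, let $(x,w)$ be correct. Lemma~\ref{lemref}(1) shows that, on $\Delta$, the term $x_iy_{u_i}$ is either zero or leaves the input of $v_i$ negative. So the outputs and the signs of the inputs on $\Delta$ are those of the reference network. In the window, the outputs sum to~\eqref{eqwindow} by $(*)$ and Lemma~\ref{lempath}. Therefore the network realizes $P_\theta$. Its inputs vanish only at edge normals, so the factorization is unique by Lemma~\ref{lemtame}.

The patterns do not depend on $\xi$. A pattern $S$ on $\Delta$ contains no free pair, so $z(S)$ and $y(S)$ do not depend on $x$. For a pattern in the window, $W_S$ is nilpotent, so they are polynomials in $x$. Choose a pattern $S$ on $\Delta$ that contains $v_i$, and a breakpoint $\omega$ at which $u_i$ is on. Then the entry $\bar z_{u_i}(S)\,y_{u_i}(\omega)$ is a non-constant affine function of $x_i$. Finally, the rows of the terms $z_i\bar y_i$ and $\bar z_iy_i$ are nonzero exactly at the patterns with $i\in S$ and $i\notin S$, respectively. These $2m$ sets of rows are non-empty and distinct by Lemma~\ref{lemref}(2). So the terms can be recognized in the unordered family, which therefore determines $\xi$.
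\end{proof}

\section{The proof: A division lemma}\label{secdiv}

In this section, the coordinates of $\theta$ are algebraically independent over $\Q$. Let $\Sc$ be the set of those patterns on the arcs of $\Delta$ that contain at most two program gates. The reference network gives scalar functions $z_i$ and vector functions $y_i,p$ on $\Sc$. We write $e_1,e_2$ for the constant functions equal to the unit vectors of $\R^2$, and we set
$$X=\operatorname{span}(1,z_1,\ldots,z_m),\qquad Y=\operatorname{span}(e_1,e_2,y_1,\ldots,y_m),\qquad H=XY,$$
where a product of spaces is the span of the pointwise products. Our aim is to recover $X$ and $Y$ from $H$. We first do this for a simpler value of $\theta$.

We split the auxiliary gates into $K/2$ pairs $\{j,j'\}$, called \textit{squares}. The \textit{special network} is obtained from the reference network by putting $W_{j'j}=1$ in every square, replacing all the other perturbed weights by zeros, and choosing rational forms $\ell_i$ at the auxiliary gates so that $\ell_1,\ldots,\ell_m$ are pairwise non-proportional. It corresponds to a rational value $\theta^0$ of $\theta$, which is not small. It has no cycles, so $\det(\mathrm{Id}-W_S)=1$ for all $S$. Until the end of the proof of Lemma~\ref{lemlinear}, the symbols $z_i,y_i,p$ refer to the special network, and the scalars are taken from an arbitrary field $\K$ of characteristic zero.

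A \textit{block} is either a square or the set of all program gates. For a block $B$, let $\Omega_B$ consist of the subsets of $B$ that have at most two elements and are not free pairs. Then $\Sc\subset\Omega=\prod\Omega_B$. Let $\V_B$ be the space of functions on $\Omega_B$ that vanish at $\varnothing$. Every function $g$ on $\Omega$ is a unique sum of \textit{components} $g_A\in\bigotimes_{B\in A}\V_B$ indexed by the sets $A$ of blocks. The \textit{degree} of $g$ is the largest $|A|$ with $g_A\neq0$. We use the same terms for vector functions.

Let $X_B$ and $Y_B$ be spanned by the $z_i$ and by the $y_i$ with $i\in B$, and let $p_B=\sum_{i\in B}y_i=\sum_{i\in B}z_i\ell_i$. The analogues of $X,Y,H$ for the special network are
$$X_0=\K\oplus\bigoplus X_B,\qquad Y_0=\K^2\oplus\bigoplus Y_B,\qquad H_0=X_0Y_0,$$
considered as spaces of functions on $\Omega$. Let $\rho_B\in X_B$ be the first coordinate of $p_B$, which is nonzero for every square. For a vector $\lambda\in\K^{K/2}$ indexed by the squares, we write $\rho_\lambda=\sum\lambda_B\rho_B$. A set $E\subset\Sc$ is \textit{$t$-thin} if the vectors $(\rho_B(S))_B\in\Q^{K/2}$ with $S\in E$ span a space of dimension at most $t$. The union of a $t$-thin set and a $t'$-thin set is $(t+t')$-thin. We set $r=\lceil3\sqrt m\rceil$, and we say \textit{thin} for $(\delta+1)r$-thin. Our choice of $m$ ensures that
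$$(\delta+1)r\leqslant K/2-7,\qquad3(r+6)\leqslant K/2,\qquad3\delta+2\leqslant\sqrt m.$$

\begin{lem}\label{lemdeg}
Let $g\neq0$ have degree $d$, and let $L$ have degree one and at least $2d+1$ nonzero components $L_B$. Then $gL$ has degree $d+1$.
\end{lem}

\begin{proof}
Let $g_A\neq0$ with $|A|=d$, let $\Sigma=\{B:L_B\neq0\}$, and put $d'=|A\cap\Sigma|$. We choose linear functionals on the spaces $\V_B$ that take the value $1$ at $L_B$ for $B\in\Sigma$ and whose tensor product is nonzero at $g_A$. For a $d'$-subset $A'\subset\Sigma$, let $c(A')$ be the result of applying them to $g_{A'\cup(A\setminus\Sigma)}$. If $gL$ has degree at most $d$, then the sum of $c$ over the $d'$-subsets of any $(d'+1)$-subset of $\Sigma$ is zero. In characteristic zero, the inclusion matrix of these two families is injective when $|\Sigma|\geqslant2d'+1$, see~\cite{Got}. So $c=0$, a contradiction.
\end{proof}

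\begin{lem}\label{lemhit}
If $E$ is thin, then a function of degree at most three that vanishes on $\Sc\setminus E$ vanishes on $\Omega$.
\end{lem}

\begin{proof}
First, let a function of degree at most four vanish on $\Sc$. For a fixed pattern of the program gates, it is a polynomial of degree at most eight in the indicators of the auxiliary gates. Such a polynomial is determined on a Boolean cube by its values on any Hamming ball of radius eight. By Lemma~\ref{lemref}(2), applied in the control variables, our function vanishes whenever at most eight data gates are on. Using the same fact in the data variables, we see that it vanishes on $\Omega$.

Now let $g$ be as in the lemma. The vectors $\lambda$ such that $\rho_\lambda$ vanishes on $E$ form a space of dimension at least seven, so one of them has at least seven nonzero coordinates. The product $g\rho_\lambda$ vanishes on $\Sc$ and hence on $\Omega$, and $g=0$ by Lemma~\ref{lemdeg}.
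\end{proof}

\begin{lem}\label{lemdiv}
Let $E$ be thin, and let $\Lambda\subset\K^{K/2}$ have codimension at most $r$. Let $g$ be a function on $\Sc\setminus E$ such that $g\rho_\lambda$ extends to a function of degree at most two for every $\lambda\in\Lambda$. Then there is a function of degree at most one that agrees with $g$ at every point where some $\rho_\lambda$ with $\lambda\in\Lambda$ is nonzero.
\end{lem}

\begin{proof}
Denote the extensions by $g_\lambda$. By Lemma~\ref{lemhit}, we have $g_\lambda\rho_\mu=g_\mu\rho_\lambda$ on $\Omega$ for all $\lambda,\mu\in\Lambda$. So the ratios $g_\lambda/\rho_\lambda$ define a single function $\tilde g$ on the set where at least one denominator is nonzero. Splitting the squares into three groups of size at least $r+5$, we find three vectors in $\Lambda$ with disjoint supports of size at least five. Let $L_1,L_2,L_3$ be the corresponding functions $\rho_\lambda$. We write points of $\Omega$ as $(S_1,S_2,S_3,S_4)$ according to these three supports and the remaining blocks.

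Fix $S_1$ with $L_1(S_1)\neq0$. Then both $\tilde g$ and $\tilde gL_2$ have degree at most two in the other blocks, so $\tilde g$ has degree at most one in them by Lemma~\ref{lemdeg}. The same holds for $S_2$ and $S_3$ in place of $S_1$. Choose $S_2',S_3'$ at which $L_2,L_3$ are nonzero. Wherever $L_1\neq0$, the function $\tilde g$ equals
$$g'=\tilde g(S_1,S_2',S_3,S_4)+\tilde g(S_1,S_2,S_3',S_4)-\tilde g(S_1,S_2',S_3',S_4).$$
Each of these three terms is defined on all of $\Omega$ and has degree at most one. For every $\lambda\in\Lambda$ we get $(g_\lambda-g'\rho_\lambda)L_1=0$ on $\Omega$, and so $g_\lambda=g'\rho_\lambda$ by Lemma~\ref{lemdeg}.
\end{proof}

\begin{lem}\label{lemlinear}
Let a scalar function $g$ and a vector function $h$ on $\Omega$ have degree at most one.

\noindent (1) If $gp\in H_0$, then $g\in X_0$.

\noindent (2) If $hX_1\subset H_0$ for a subspace $X_1\subset X_0$ of codimension at most $r$, then $h\in Y_0$.

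\noindent (3) If $gY_1\subset H_0$ for a subspace $Y_1\subset Y_0$ of codimension at most $r$, then $g\in X_0$.
\end{lem}

\begin{proof}
Let $B$ be a block and $B'=\{j,j'\}$ a different square. Let $\chi,\chi'$ be the indicators of $j,j'$. We have $z_j=\chi+\chi\chi'$ and $z_{j'}=\chi'$, so $\chi,z_j,z_{j'}$ is a basis of $\V_{B'}$. The space $Y_{B'}$ is spanned by $\chi\ell_j$ and $p_{B'}=z_j\ell_j+z_{j'}\ell_{j'}$. The $\{B,B'\}$ component of an element of $H_0$ lies in $X_BY_{B'}+Y_BX_{B'}$, so it has the form
\begin{equation}\label{eqcomp}
(g_1\ell_j)\,\chi+(g_2\ell_j+h_1)\,z_j+(g_2\ell_{j'}+h_2)\,z_{j'},\qquad g_1,g_2\in X_B,\quad h_1,h_2\in Y_B.
\end{equation}
Also, an element of $Y_B$ whose values are all proportional to $\ell_j$, or all proportional to $\ell_{j'}$, is zero. Indeed, the value of $\sum_{i\in B}\mu_iy_i$ at $\{i\}$ is $\mu_i\ell_i$.

In (1), the component of $gp$ is $g_Bp_{B'}+p_Bg_{B'}$. Comparing its coefficient of $z_j$ with~\eqref{eqcomp}, we get $(g_B-g_2)\ell_j\in Y_B$. Hence $g_B=g_2\in X_B$.

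In (2), consider the elements of $X_1$ that lie in the sum of the spaces $X_{B'}$ over the squares $B'\neq B$. They form a space of dimension at least $K-2-r>K/2$, which therefore projects onto one of the two-dimensional spaces $X_{B'}$. For this $B'$, there is $L\in X_1$ with $L_B=0$ and $L_{B'}=z_j$. The component of $hL$ is $h_Bz_j$. The coefficient of $z_{j'}$ in~\eqref{eqcomp} gives $g_2=0$, and then $h_B=h_1\in Y_B$.

In (3), the same argument gives $B'$ and $L\in Y_1$ with $L_B=0$ and $L_{B'}=\chi\ell_j$. The component of $gL$ is $g_B\ell_j\chi$, so $g_B=g_1\in X_B$. Since $B$ was arbitrary, the proof is complete.
\end{proof}

Consider the families $(1,z_i)$, $(e_1,e_2,y_i)$, and
\begin{equation}\label{eqbasis}
e_1,\quad e_2,\quad z_ie_1,\quad z_ie_2,\quad z_iy_j\quad(\mbox{$i\neq j$, and $\{i,j\}$ is not a free pair}).
\end{equation}
For the special network, each family is linearly independent on $\Omega$. To see this, evaluate a relation at $\varnothing$, at the singletons, and then at the pairs $\{i,j\}$, where $z_i,z_j$ are nonzero and $y_i,y_j$ are non-proportional by~\eqref{eqinv}. By Lemma~\ref{lemhit}, the families remain independent on $\Sc\setminus E$ for every thin $E$.

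We return to the algebraically independent $\theta$. A minor that is nonzero at $\theta^0$ is nonzero at $\theta$, so the three families are again independent on every such $\Sc\setminus E$. The tensors
\begin{equation}\label{eqker}
z_i\otimes\bar y_i,\qquad\bar z_i\otimes y_i,\qquad z_i\otimes y_j\quad(\mbox{$\{i,j\}$ is a free pair})
\end{equation}
lie in the kernel of the multiplication map $X\otimes Y\to H$. Modulo these tensors, we can express first $z_i\otimes y_i$ and then $1\otimes y_i$ through the tensors corresponding to~\eqref{eqbasis}. Therefore, on $\Sc\setminus E$, \textit{the family~\eqref{eqbasis} is a basis of $H$, and the family~\eqref{eqker} spans the kernel}. In particular, restriction to $\Sc\setminus E$ is injective on $X$, $Y$ and $H$, and we keep these names for the restricted spaces.

\begin{thr}\label{thrdiv}
Let $E$ be $\delta r$-thin. Let $g$ be a real scalar function and $h$ a real vector function on $\Sc\setminus E$.

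\noindent (1) If $ge_1,gp\in H$, then $g\in X$.

\noindent (2) If $hX''\subset H$ for a subspace $X''\subset X$ of codimension at most $r$, then $h$ agrees with an element of $Y$ outside an $r$-thin set.

\noindent (3) If $gY''\subset H$ for a subspace $Y''\subset Y$ of codimension at most $r$, then $g$ agrees with an element of $X$ outside an $r$-thin set.
\end{thr}

\begin{proof}
By Chevalley's extension theorem, there is a valuation ring $\Oc$ of the field $\R$ that contains $\Q[\theta]$ and whose residue map $\Oc\to\K$ sends $\theta$ to $\theta^0$. The \textit{reduction} of a subspace $Q\subset\R^N$ is the image of $Q\cap\Oc^N$ in $\K^N$. It has the same dimension as $Q$, as one sees by normalizing a basis at a maximal minor of the least valuation. The determinants in~\eqref{eqinv} are units of $\Oc$, and our bases stay independent at $\theta^0$. So the reductions of $X,Y,H$ are $X_0,Y_0,H_0$ on the complement of any thin set.

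(1) Let $Q\supset X$ be the space of all functions that satisfy the assumption. Any $g_0$ in its reduction satisfies $g_0e_1,g_0p\in H_0$ on $\Sc\setminus E$, with $p$ taken in the special network. The first inclusion extends $g_0$ to a function of degree at most two, and the second one then holds on $\Omega$ by Lemma~\ref{lemhit}. Lemma~\ref{lemdeg}, applied to the first coordinate of $p$, shows that $g_0$ has degree at most one. By Lemma~\ref{lemlinear}(1) we have $g_0\in X_0$. Thus $\dim Q\leqslant\dim X$, and $Q=X$.

(2) Let $X_1\subset X_0$ be the reduction of $X''$, and let $\Lambda=\{\lambda:\rho_\lambda\in X_1\}$. This space has codimension at most $r$, so the set $E'\subset\Sc$ of common zeros of these $\rho_\lambda$ is $r$-thin. On $\Sc\setminus(E\cup E')$, consider the space $Q\supset Y$ of all vector functions whose products with $X''$ lie in $H$. Any $h_0$ in its reduction satisfies $h_0X_1\subset H_0$ on this set. By Lemma~\ref{lemdiv}, both coordinates of $h_0$ extend to functions of degree at most one. The inclusion then holds on $\Omega$ by Lemma~\ref{lemhit}, and $h_0\in Y_0$ by Lemma~\ref{lemlinear}(2). Hence $Q=Y$.

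(3) Let $Y_1$ be the reduction of $Y''$, and let $\Lambda=\{\lambda:\sum\lambda_Bp_B\in Y_1\}$. The first coordinate of $\sum\lambda_Bp_B$ is $\rho_\lambda$, so the argument in (2) applies, with Lemma~\ref{lemlinear}(3) at the last step.
\end{proof}

\section{The proof: Rigidity of factorizations}\label{secrig}

Let $M$ be the slack matrix of a polygon $P$, and let
\begin{equation}\label{eqfact}
\varphi_P(\omega)-p(\omega)=\sum_{l=1}^kg_l(p)h_l(\omega),\qquad g_l,h_l\geqslant0,
\end{equation}
be any factorization. We regard a function on the edge normals as a vector function on the vertices, whose value at a vertex is the linear form with the prescribed values at the two adjacent normals. This identification is linear and injective. It turns the coordinates of $\omega$ into $e_1,e_2$, and it turns $\varphi_P$ into the function $p$ that assigns to every vertex its position. Let $X'$ and $Y'$ be the spans of the $g_l$ and of the $h_l$, and let $H'=X'Y'$. Since $M$ has rank three, $X'$ contains $1$ and the coordinates of $p$, and $Y'$ contains $e_1,e_2,p$. Sylvester's inequality gives
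\begin{equation}\label{eqsyl}
\dim X'+\dim Y'\leqslant k+3.
\end{equation}
The slack of a vertex at an adjacent edge is zero, so nonnegativity implies that $g_lh_l=0$ for every $l$. The next lemma is an infinitesimal form of the parameter counts in~\cite{FRT, Pad}.

\begin{lem}\label{lemder}
For every derivation $\partial:\R\to\R$, the function $\partial p$ belongs to $H'$.
\end{lem}

\begin{proof}
Write~\eqref{eqfact} as $U_0V_0=UV$, where $U_0$ has the rows $(1,p)$ and $V_0$ has the columns $(\varphi_P(\omega),-\omega)$. Applying $\partial$ entrywise, we get
$$(\partial U)V-(\partial U_0)V_0=U_0(\partial V_0)-U(\partial V).$$
The rows on the left lie in $Y'$, and the columns on the right lie in $X'$. So this matrix belongs to $X'\otimes Y'$. If the vertex $p$ lies on the edge with the normal $\omega$, then for every $l$ one of the numbers $g_l(p),h_l(\omega)$ is zero. Hence the $(p,\omega)$ entry of $(\partial U)V$ is zero, and the entry of our matrix is $(\partial p)(\omega)$. This means that the multiplication map sends the matrix to $\partial p$.
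\end{proof}

\begin{thr}\label{thrrig}
Let the coordinates of $\theta$ be algebraically independent over $\Q$. Then $\xc(P_\theta)\geqslant2m$. Every factorization of size $2m$ of the slack matrix of $P_\theta$ comes, after a permutation, from our network with some real values of the free entries.
\end{thr}

\begin{proof}
\textit{Step 1: Counting dimensions.} Differentiation of~\eqref{eqinv} shows that, on $\Sc$, the partial derivative of $p$ with respect to $W_{ij}$ is $z_iy_j$. The derivatives with respect to the coordinates of $\ell_i$ are $z_ie_1,z_ie_2$. The partial derivatives in $\theta$ extend from $\Q(\theta)$ to derivations of $\R$. By Lemma~\ref{lemder} and~\eqref{eqcount}, the restriction of $H'$ to $\Sc$ contains $m^2+m+2-\delta$ members of the basis~\eqref{eqbasis}. So
\begin{equation}\label{eqlow}
\dim(H\cap H')\geqslant m^2+m+2-\delta>m^2+2\quad\mbox{on $\Sc\setminus E$, for every thin $E$.}
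\end{equation}
If the terms $g_l\otimes h_l$ are linearly independent, then~\eqref{eqsyl} and the relations $g_lh_l=0$ give $\dim H'\leqslant\lfloor(k+3)^2/4\rfloor-k$. This is at most $m^2+2$ for $k<2m$. The terms of an optimal factorization are independent by Carath\'eodory's theorem, so $\xc(P_\theta)\geqslant2m$. From now on $k=2m$. Then the factorization is optimal, and $\dim H'\leqslant m^2+m+2$.

For a thin $E$, let $e(E)$ be the dimension of $(H+H')/H$ on $\Sc\setminus E$. We have proved that $e(E)\leqslant\delta$. On $\Sc\setminus E$, the dimensions of $X'$ and $Y'$ have a product at least $m^2$ by~\eqref{eqlow}, and a sum at most $2m+3$. So each of them is at least $m-2\sqrt m$.

\smallskip

\textit{Step 2: Recovering the two spaces.} Let $E$ be $\delta r$-thin. We claim that either $X'\subset X$ and $Y'\subset Y$ on $\Sc\setminus E$, or there is an $r$-thin $E'$ with $e(E\cup E')<e(E)$. All spaces in the proof of this claim are restricted to $\Sc\setminus E$.

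The conditions $ge_1,gp\in H$ define a subspace of codimension at most $2\delta$ in $X'$. By Theorem~\ref{thrdiv}(1), we get $\dim(X\cap X')\geqslant m-2\sqrt m-2\delta$. Suppose that $h\in Y'\setminus Y$. The space $X''=\{g\in X\cap X':gh\in H\}$ has codimension at most $2\sqrt m+3\delta+1\leqslant r$ in $X$. By Theorem~\ref{thrdiv}(2), there is $y\in Y$ such that $h-y$ is supported on an $r$-thin set $E'$. This function is nonzero and belongs to $H+H'$. It does not belong to $H$, since restriction to $\Sc\setminus(E\cup E')$ is injective on $H$. Thus $e(E\cup E')<e(E)$.

Suppose now that $Y'\subset Y$ and $g\in X'\setminus X$. The space $Y''=\{h\in Y':gh\in H\}$ has codimension at most $2\sqrt m+\delta+2\leqslant r$ in $Y$. By Theorem~\ref{thrdiv}(3), there is $z\in X$ such that $g-z$ has an $r$-thin support, and we apply the same argument to $(g-z)e_1$. This proves the claim.

Starting with $E=\varnothing$, we can decrease $e(E)$ at most $\delta$ times. So there is a $\delta r$-thin $E$ such that $X'\subset X$ and $Y'\subset Y$ on $\Sc\setminus E$. We fix this $E$.

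\smallskip

\textit{Step 3: Recovering the terms.} On $\Sc\setminus E$, every term $g_l\otimes h_l$ lies in the kernel of the multiplication map on $X\otimes Y$. By~\eqref{eqker}, it has the form
$$\sum_i\alpha_i\,z_i\otimes\bar y_i+\sum_j\beta_j\,\bar z_j\otimes y_j+\sum_{i,j}\gamma_{ij}\,z_i\otimes y_j,$$
where $\gamma_{ij}=0$ unless $\{i,j\}$ is a free pair. We write this tensor as a matrix in the bases $(1,z_i)$ and $(e_1,e_2,y_j)$; its rank is at most one. In the columns $e_1,e_2$, the row $1$ is zero and the row $z_i$ equals $-\alpha_i\ell_i$. The entry at $(1,y_j)$ is $\beta_j$, and the entry at $(z_i,y_j)$ is $(\beta_j-\alpha_i)W_{ij}+\gamma_{ij}$ for $i\neq j$. In particular, the coefficients $\alpha,\beta,\gamma$ are uniquely determined.

The forms $\ell_i$ are pairwise non-proportional, so at most one $\alpha_i$ is nonzero. If $\alpha_i\neq0$, then all rows other than $z_i$ vanish, and so $\beta=0$. Suppose that $\alpha=0$ and $\beta_j\beta_{j'}\neq0$ with $j\neq j'$. For an auxiliary gate $i\neq j,j'$, the minor in the rows $1,z_i$ and the columns $y_j,y_{j'}$ is $\beta_j\beta_{j'}(W_{ij'}-W_{ij})\neq0$, a contradiction. If $\alpha=0$ and only $\beta_j$ is nonzero, then all columns other than $y_j$ vanish.

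So every term has at most one nonzero coefficient among the $\alpha_i$ and $\beta_j$. The sum of the terms is the function $(S,S')\mapsto p(S')-p(S)$. By~\eqref{eqdual}, its coefficients are $\alpha_i=\beta_j=1$ and $\gamma=0$. There are only $2m$ terms, so they are
$$z_i\otimes\Big(\bar y_i-\sum_j\gamma'_{ij}y_j\Big)\quad\mbox{and}\quad\Big(\bar z_j+\sum_i\gamma'_{ij}z_i\Big)\otimes y_j$$
for a single real matrix $\gamma'$ supported on the free entries. These are the terms of~\eqref{eqdual} for the network $W+\gamma'$. After renumbering and rescaling, we have $g_i=z_i$ and $h_{m+j}=y_j$ on $\Sc\setminus E$. The scaling factors are positive because $g_i,z_i$ are nonnegative, and the forms $h_{m+j}(S),y_j(S)$ are nonnegative on the arc with the pattern $S$.

It follows that the restrictions of $X'$ and $Y'$ to $\Sc\setminus E$ have dimensions $m+1$ and $m+2$. By~\eqref{eqsyl}, both restriction maps are injective. So the linear relations that express $p$ and the $g_{m+j}$ through $1,g_1,\ldots,g_m$ hold at all vertices. Likewise, those that express $\varphi_P$ and the $h_i$ through $\omega,h_{m+1},\ldots,h_{2m}$ hold at all edge normals. These relations say that the vectors $(g_i(p))_{i\leqslant m}$ and $(h_{m+j}(\omega))_{j\leqslant m}$ are feasible for the network $W+\gamma'$, that this network realizes $P_\theta$, and that~\eqref{eqfact} comes from it.
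\end{proof}

To complete the proof of the Universality theorem, we put $k=2m$ and pass to a rational $\theta$. We call a value of $\theta$ with coordinates in $(-\zeta,\zeta)$ \textit{bad} if the slack matrix of $P_\theta$ is the sum of a family of $2m$ nonnegative matrices of rank at most one that is not a permutation of $A(\xi,\theta)$ for any $\xi\in F$. By Theorems~\ref{thrnet} and~\ref{thrrig}, a point with algebraically independent coordinates is not bad.

The matrices in $A(\xi,\theta)$ are distinct, so a family of size $2m$ fails to be their permutation exactly when one of them is missing from it. Hence the bad set is defined by a formula with two blocks of quantifiers, in which the number of variables, the number of polynomials and their degrees are bounded by a polynomial in the input size $N$. We use Renegar's bound for quantifier elimination~\cite{Ren}: a formula with a fixed number of quantifier blocks and $a$ polynomials of degree at most $d\geqslant2$ in $v$ variables is equivalent to a quantifier-free formula in which the number and the degrees of the polynomials are at most $(ad)^{v^{O(1)}}$. Let $\Pi(\theta)$ be the product of the nonzero polynomials in the resulting description of the bad set. Its degree is at most $2^{N^{O(1)}}$.

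If $\Pi$ were nonzero at a bad point, then a whole neighborhood of this point would be bad. This is impossible, since points with algebraically independent coordinates are dense. So $\Pi$ vanishes on the bad set. We choose the coordinates of $\theta$ independently and uniformly from an equally spaced rational grid in $(-\zeta,\zeta)$, whose size is one hundred times the above bound on $\deg\Pi$. These numbers have polynomial length, and the Schwartz--Zippel lemma shows that $\theta$ is bad with probability at most $0.01$. If $\theta$ is not bad, then $P_\theta$ has all the required properties by Theorem~\ref{thrnet}. The same theorem gives $\xc(P_\theta)\leqslant2m$ for every $\theta$ whenever $F$ is non-empty. The Universality theorem is proved.

\end{document}
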